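\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\lrin}[1]{\overset{#1}{\longleftrightarrow}}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\pcap}{pCap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
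\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Conductances of trees of cubes and application to\\ the capacity of critical percolation clusters in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We estimate the probability that a critical percolation cluster on $\ZZ^d$ meets a given set, for the nearest-neighbour model with $d\geq 11$ and the sufficiently spread-out model with $d\geq 7$.
We show that this probability is controlled by a concave recursion on a tree of cubes, and hence by an effective conductance.
It follows that a point $z$ is connected to a finite set $A$ with probability of order $\dist(z,A)^{2-d}\capa(A)$, uniformly as soon as $\dist(z,A)\geq \diam A$, where $\capa$ is the Riesz capacity of index $d-4$.
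This proves a conjecture of Asselah, Schapira and Sousi.
We then obtain matching bounds for an arbitrary set in arbitrary position and for the connection of two sets, as well as a Wiener-type test for the incipient infinite cluster.
For instance, a coordinate subspace at distance $r$ is reached with probability of order: (i)~$r^{-2}$ if its codimension is at most three; (ii)~$r^{-2}/\log r$ if its codimension is four.
\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction and main results}

Let $\PP$ be the law of Bernoulli bond percolation on $\ZZ^d$ at its critical parameter $p_c$, and let $|x|$ be the supremum norm.
We work in one of the two usual high-dimensional settings.
The first is the nearest-neighbour model with $d\geq 11$, for which we put $L=1$.
The second is the spread-out model with $d\geq 7$, whose edges are the pairs with $0<|x-y|\leq L$, for a fixed and sufficiently large $L$.
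All constants, including those implicit in $\asymp$, depend only on $d$ and $L$.

We write $\Lambda(x,r):=\{y:|y-x|\leq r\}$, $\langle x\rangle:=\max(1,|x|)$ and $G_k(x):=\langle x\rangle^{k-d}$.
By \cite{HHS03} in the spread-out case and \cite{Har08,FH17} in the nearest-neighbour case, the two-point function satisfies
\begin{equation}
\label{eq:twopoint}
\tau(x,y):=\PP(x\lr y)\asymp G_2(x-y)\,.
\end{equation}
Our goal is to replace the point $y$ in \eqref{eq:twopoint} by an arbitrary set $A$, with constants that do not depend on $A$.

For critical branching models, the answer is given by the Riesz capacity of index $d-4$.
See \cite{Dyn91,DLG97} for super-Brownian motion, and \cite{Zhu16,ASS23} for branching random walks.
These works rest on the branching property, which percolation does not have.
For percolation, the classical case is the complement of a box, treated by Kozma and Nachmias \cite{KN11}.
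The closest earlier work is that of Asselah, Schapira and Sousi \cite{ASS25}.
They prove that the limit
\[
\pcap(A):=\lim_{|z|\to\infty}\frac{\PP(z\lr A)}{\tau(0,z)}
\]
exists for every finite $A$, they estimate it for balls, and they conjecture that it is always of the same order as the Riesz capacity of index $d-4$.
The lower bound is a second moment computation, so the content of the conjecture is the upper bound.

Our approach is the one that Ayuso Ventura and Berger \cite{AVB24} follow, after Pemantle and Peres \cite{PP10}, for the random cluster model on a Galton--Watson tree: find a concave recursion, compare it with a conductance, and use Thomson's principle.
There, the recursion is an identity provided by the underlying tree.
Here the graph is $\ZZ^d$, the tree is made of the cubes that meet $A$, and the main task is to find a quantity that obeys such a recursion.

\subsection{Riesz capacity and resistive networks}

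For a finite non-empty set $A\subset\ZZ^d$, define
\[
\capa(A):=\Big(\min_{\mu}\cE(\mu)\Big)^{-1}\,,\qquad \cE(\mu):=\sum_{x,y}\mu(x)\mu(y)\,G_4(x-y)\,,
\]
where $\mu$ ranges over probability measures on $A$. We set $\capa(\emptyset):=0$.

\begin{remark}
\label{rem:cap}
The capacity is non-decreasing, and $1\leq\capa(A)\leq\max(1,\diam A)^{d-4}$ if $A\neq\emptyset$.
It is also subadditive: if $\mu$ lives on a disjoint union $A\cup B$, dropping the cross terms gives
$\cE(\mu)\geq \mu(A)^2/\capa(A)+\mu(B)^2/\capa(B)\geq 1/(\capa(A)+\capa(B))$.
\end{remark}

Fix an integer $M\geq 2$.
A \emph{cube} of level $j\geq 0$ is a set $Q=M^jk+\{0,\dots,M^j-1\}^d$ with $k\in\ZZ^d$, and its side is $\ell_Q:=M^j$.
Given a cube $Q_0$ of level $n\geq 1$ and a non-empty set $A\subset Q_0$, the cubes contained in $Q_0$ that meet $A$ form a tree $T$ for inclusion.
Its root is $Q_0$ and its leaves are the points of $A$.
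We write $Q'\leftarrow Q$ when $Q'$ is a child of $Q$ in $T$.

Given $\kappa>0$, we put on the edge above $Q$ the resistance
\[
R_Q:=\kappa\,\ell_Q^{4-d}\,,
\]
and we let $\cC_Q$ be the effective conductance between $Q$ and the leaves below it, with $\cC_Q=+\infty$ at a leaf.
Thomson's principle (see \cite[Ch.~2]{LP16}) reads
\begin{equation}
\label{eq:thomson}
\frac{1}{\cC_{Q_0}}=\min_\mu\sum_{Q\in T\setminus\{Q_0\}}R_Q\,\mu(Q)^2\,,
\end{equation}
the minimum being again over probability measures on $A$.
The next lemma is a discrete form of a classical comparison between Euclidean and tree energies \cite{BP92,PP95}.

\begin{lemma}
\label{lem:energy}
We have $\cC_{Q_0}\leq \kappa^{-1}(2M+1)^d\capa(A)$.
\end{lemma}

\begin{proof}
For $x,y\in Q_0$, let $j\in\{0,\dots,n-1\}$ be such that $M^j\leq\langle x-y\rangle<M^{j+1}$.
Then $G_4(x-y)\leq M^{j(4-d)}$, and the cubes of level $j$ containing $x$ and $y$ have indices $k,k'$ with $|k-k'|\leq M$.
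Since $\mu(Q)\mu(Q')\leq\frac12(\mu(Q)^2+\mu(Q')^2)$, we obtain
$\cE(\mu)\leq(2M+1)^d\sum_{Q\neq Q_0}\ell_Q^{4-d}\mu(Q)^2$, and we conclude with \eqref{eq:thomson}.
\end{proof}

\subsection{Concave recursions on trees}

By the series and parallel laws, at every cube $Q\in T$ which is not a leaf,
\begin{equation}
\label{eq:conductance}
\cC_Q=\sum_{Q'\leftarrow Q}\frac{\cC_{Q'}}{1+R_{Q'}\cC_{Q'}}\,,
\end{equation}
where a summand equals $1/R_{Q'}$ if $\cC_{Q'}=+\infty$.
The following comparison is the case $s=1$ of the one in \cite[Thm.~3.2]{PP10} and \cite[\S1.2]{AVB24}.
Its use for percolation on trees goes back to Lyons \cite{Lyo92}.

\begin{proposition}
\label{prop:compare}
Let $(X_Q)_{Q\in T}$ be non-negative numbers such that, whenever $Q$ is not a leaf,
\begin{equation}
\label{eq:recursion}
X_Q\leq\sum_{Q'\leftarrow Q}\frac{X_{Q'}}{1+R_{Q'}X_{Q'}}\,.
\end{equation}
Then $X_Q\leq\cC_Q$ for all $Q\in T$.
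\end{proposition}

\begin{proof}[Quick proof]
The claim is trivial at the leaves. It passes from the children to their parent by \eqref{eq:conductance}, because $x\mapsto x/(1+Rx)$ is increasing.
\end{proof}

\subsection{Main results: hitting probabilities of critical clusters}

\subsubsection{Case of a point and a set}

Our first result proves the conjecture of \cite{ASS25}, in a form that does not require $z$ to tend to infinity.

\begin{theorem}
\label{thm:main}
For every finite non-empty $A\subset\ZZ^d$ and every $z$ with $\dist(z,A)\geq\max(1,\diam A)$,
\[
\PP(z\lr A)\asymp\dist(z,A)^{2-d}\,\capa(A)\,.
\]
In particular, $\pcap(A)\asymp\capa(A)$.
\end{theorem}

In fact, no restriction on $A$ or $z$ is needed once the scales are separated. For $j\geq 0$, let
\[
A_j(z):=\{x\in A:\ 2^j\leq\langle x-z\rangle<2^{j+1}\}\,.
\]

\begin{theorem}
\label{thm:general}
For every $A\subset\ZZ^d$, finite or not, and every $z\in\ZZ^d$,
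\[
\PP(z\lr A)\asymp W(z,A):=\sum_{j\geq0}2^{j(2-d)}\capa\big(A_j(z)\big)\,.
\]
\end{theorem}

This is the percolation counterpart of the capacitary estimates for the equation $\Delta u=u^2$, see \cite{DLG97,Lab03}.
Taking for $A$ the complement of a box gives back the one-arm exponent of \cite{KN11}.
This is not a new proof of that exponent, since we use the half-space estimates of \cite{CH20}, which rely on it.

\subsubsection{Case of two sets}

\begin{theorem}
\label{thm:twosets}
Let $A,B$ be finite non-empty sets with $D:=\dist(A,B)\geq\max(1,\diam A,\diam B)$. Then
\[
\PP(A\lr B)\asymp\min\big\{1,\ D^{2-d}\capa(A)\capa(B)\big\}\,.
\]
\end{theorem}

\subsubsection{Case of the incipient infinite cluster}

Let $\PP_\infty$ be a weak limit point of $\PP(\,\cdot\mid 0\lr w)$ as $|w|\to\infty$.
For the spread-out model, van der Hofstad and J\'arai \cite{HJ04} proved that the limit exists and that
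\begin{equation}
\label{eq:iiclower}
\PP_\infty(0\lr x)\geq c\,G_4(x)\qquad\text{for all }x\in\ZZ^d\,.
\end{equation}
Hitting probabilities of a fixed set from far away are studied in \cite{ASS25}.
The next estimate is uniform, which allows us to treat infinite sets.

\begin{theorem}
\label{thm:iic}
For $A\subset\ZZ^d$, let $\Gamma(A):=\sum_{j\geq0}2^{j(4-d)}\capa(A_j(0))$.
\begin{itemize}
\item We have $\PP_\infty(0\lr A)\leq C\min\{1,\Gamma(A)\}$. If $\Gamma(A)<\infty$, the cluster of $0$ contains $\PP_\infty$-almost surely finitely many points of $A$.
\item Assume \eqref{eq:iiclower}, which holds in the spread-out model. Then $\PP_\infty(0\lr A)\geq c\min\{1,\Gamma(A)\}$. If $\Gamma(A)=\infty$, the cluster of $0$ contains infinitely many points of $A$ with $\PP_\infty$-probability at least $c$.
\end{itemize}
\end{theorem}

We expect this last probability to be one, but we do not prove a zero-one law.
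We end with an example. In codimension four, a first moment bound misses the logarithm.

\begin{corollary}
\label{cor:subspace}
Let $V_k:=\ZZ^k\times\{0\}^{d-k}$ with $1\leq k\leq d-1$. If $r:=\dist(z,V_k)\geq2$, then
\[
\PP(z\lr V_k)\asymp
\begin{cases}
r^{k+2-d}&\text{if }k<d-4\,,\\
r^{-2}/\log r&\text{if }k=d-4\,,\\
r^{-2}&\text{if }k>d-4\,.
\end{cases}
\]
Moreover, $\Gamma(V_k)=\infty$ if and only if $k\geq d-4$.
\end{corollary}

\subsection{Organisation of the paper}

The core of the paper is Section~\ref{sec:recursion}, where we construct a solution of \eqref{eq:recursion} from the percolation model. The other sections are arranged as follows.
\begin{itemize}
\item Section~\ref{sec:prelim} states the results that we quote and proves two preliminary estimates.
\item Section~\ref{sec:point} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:general}.
\item Sections~\ref{sec:twosets} and~\ref{sec:iic} contain those of Theorems~\ref{thm:twosets} and~\ref{thm:iic}.
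\item Appendix~\ref{app:path} proves a lemma on open paths needed in Section~\ref{sec:iic}, and Appendix~\ref{app:flat} proves Corollary~\ref{cor:subspace}.
\end{itemize}

\section{Some useful preliminaries on high-dimensional percolation}
\label{sec:prelim}

\subsection{Correlation inequalities and known estimates}

We use two standard facts about product measures, see \cite[Ch.~2]{Gri99}.
Harris' inequality says that two increasing events, or two decreasing events, are positively correlated.
The BK inequality says that increasing events occur on disjoint finite sets of open coordinates with probability at most the product of their probabilities.

Together with \eqref{eq:twopoint}, the tree-graph inequalities of Aizenman and Newman \cite{AN84} give
\begin{align}
\label{eq:tree3}
\PP(x_1\lr x_2,\ x_1\lr x_3)&\leq C\sum_vG_2(v-x_1)G_2(v-x_2)G_2(v-x_3)\,,\\
\label{eq:tree4}
\PP(x_1\lr x_2,\ x_1\lr x_3,\ x_1\lr x_4)&\leq C\big(\cD(x_1,x_2;x_3,x_4)+\cD(x_1,x_3;x_2,x_4)+\cD(x_2,x_3;x_1,x_4)\big)\,,
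\end{align}
where
\[
\cD(x,x';y,y'):=\sum_{v,v'}G_2(x-v)G_2(x'-v)G_2(v-v')G_2(v'-y)G_2(v'-y')\,.
\]

For $U\subset\ZZ^d$, let $\partial U$ be the set of vertices of $U$ having a neighbour outside $U$, and write $\lrin{U}$ for a connection by an open path with all its vertices in $U$.
A \emph{half-space} is a set of the form $\{x:\pm x_i\geq t\}$.
If $U$ is a box and $x\in\partial U$, there is a half-space $\HH_x\supset U$ with $x\in\partial\HH_x$.

\begin{theorem}[Chatterjee and Hanson \cite{CH20}; see also \cite{CHS23} for \eqref{eq:halftwo}]
For every half-space $\HH$, all $x\in\partial\HH$, $y\in\HH$ and $r\geq1$,
\begin{align}
\label{eq:halfarm}
\PP\big(x\lrin{\HH}\Lambda(x,r)^c\big)&\leq Cr^{-3}\,,\\
\label{eq:halftwo}
\PP\big(x\lrin{\HH}y\big)&\leq C\langle x-y\rangle^{1-d}\,.
\end{align}
\end{theorem}

These bounds are usually stated for $x$ on the bounding hyperplane.
Any other $x\in\partial\HH$ is adjacent to a point of that hyperplane, so Harris' inequality gives the version above.
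The bound \eqref{eq:halftwo} is needed only for Theorem~\ref{thm:twosets}, and the next result only for Theorem~\ref{thm:iic}.

\begin{theorem}[Hutchcroft, Michta and Slade \cite{HMS23}]
For $p\leq p_c$, the two-point function at parameter $p$ satisfies
\begin{equation}
\label{eq:nearcritical}
\tau_p(x,y)\leq C\,G_2(x-y)\exp\big(-c\,(p_c-p)^{1/2}|x-y|\big)\,.
\end{equation}
\end{theorem}

\subsection{Convolution bounds}

Since $d>6$, we have the standard bounds $G_2*G_2\leq CG_4$ and $G_2*G_4\leq C$, see \cite[Prop.~1.7]{HHS03}.
One of $|v-x|$ and $|v-y|$ is at least $|x-y|/2$, so
\begin{equation}
\label{eq:split}
G_2(v-x)G_2(v-y)\leq C\,G_2(x-y)\big(G_2(v-x)+G_2(v-y)\big)\,.
\end{equation}
Summing against $G_2(v-z)$ yields
\begin{equation}
\label{eq:star}
\sum_vG_2(v-x)G_2(v-y)G_2(v-z)\leq C\,G_2(x-y)\big(G_4(x-z)+G_4(y-z)\big)\,.
\end{equation}
Let $\Sigma(x,y,z)$ be the sum of the three products of two factors among $G_4(x-y)$, $G_4(x-z)$, $G_4(y-z)$. We also have
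\begin{equation}
\label{eq:sigma}
\sum_vG_2(v-x)G_2(v-y)G_4(v-z)\leq C\,\Sigma(x,y,z)\,.
\end{equation}
Indeed, let $r:=\min(\langle x-z\rangle,\langle y-z\rangle)$.
The points with $|v-z|\geq r/2$ contribute at most $Cr^{4-d}G_4(x-y)$.
The others contribute at most $Cr^4G_2(x-z)G_2(y-z)\leq CG_4(x-z)G_4(y-z)$.

\subsection{Sources, and the probability of reaching a cube}

A \emph{source} is a pair $\sigma=(z,U)$ of one of the following two types:
\begin{itemize}
\item $U=\ZZ^d$ and $z$ is arbitrary, in which case we set $\beta:=d-2$;
\item $U$ is a half-space and $z\in\partial U$, in which case we set $\beta:=d-1$.
\end{itemize}
By \eqref{eq:twopoint} and \eqref{eq:halftwo}, in both cases
\begin{equation}
\label{eq:source}
\PP\big(z\lrin{U}v\big)\leq C\langle z-v\rangle^{-\beta}\qquad\text{for all }v\in\ZZ^d\,.
\end{equation}
Let $K:=2L+4$. We say that $\sigma$ is \emph{admissible} for a cube $Q$ if $\dist(z,Q)\geq K\ell_Q$, and we then set
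\[
w_Q(\sigma):=\dist(z,Q)^{-\beta}\,.
\]
If $Q'\subset Q$, a source admissible for $Q$ is admissible for $Q'$, and $w_{Q'}(\sigma)\leq w_Q(\sigma)$.

Let $Q^*:=\{x:\dist(x,Q)\leq\ell_Q\}$.
An edge is \emph{inner} for $Q$ if both its endpoints lie in $Q^*$, and \emph{outer} otherwise.
We denote by $\cF_Q$ the $\sigma$-field generated by the outer edges.
The event $\{z\lrin{U}Q^*\}$ belongs to $\cF_Q$, since a path may be stopped at its first visit to $Q^*$.
The following bound is a uniform version of the upper bound for balls in \cite{ASS25}.

\begin{lemma}
\label{lem:cube}
There is a constant $C_1$, independent of $M$, such that for every cube $Q$ and every source $\sigma=(z,U)$ admissible for $Q$,
\[
\PP\big(z\lrin{U}Q^*\big)\leq C_1\,\ell_Q^{d-4}\,w_Q(\sigma)\,.
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_Q$ and consider the box $S:=\{x:\dist(x,Q)\leq2\ell+L\}$.
By the choice of $K$, we have $\dist(z,S)\geq\frac12\dist(z,Q)$.
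Take an open self-avoiding path in $U$ from $z$ to $Q^*$, and let $x$ be the vertex following its last visit to $S^c$.
Then $x\in\partial S$ and $\dist(x,Q^*)>\ell$, and the rest of the path stays in $S\subset\HH_x$.
The BK inequality, \eqref{eq:source} and \eqref{eq:halfarm} give
\[
\PP\big(z\lrin{U}Q^*\big)\leq\sum_{x\in\partial S}\PP\big(z\lrin{U}x\big)\,\PP\big(x\lrin{\HH_x}\Lambda(x,\ell)^c\big)\leq C\ell^{d-1}\,w_Q(\sigma)\,\ell^{-3}\,.\qedhere
\]
\end{proof}

\subsection{Two configurations that agree outside a cube}

We compute the second moment of a conditional probability by resampling the inner edges, a device that is standard in the study of noise sensitivity, see e.g.\ \cite{GPS10}.

\begin{lemma}
\label{lem:twocopies}
There is a constant $C_2$ such that the following holds for all $M\geq2K$.
Let $Q'$ be a child of a cube $Q$, let $A'\subset Q'$, and let $X\geq0$ be such that
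\begin{equation}
\label{eq:assumeX}
\PP(v\lr A')\leq X\dist(v,Q')^{2-d}\qquad\text{whenever }\dist(v,Q')\geq K\ell_{Q'}\,.
\end{equation}
Then, for every source $\sigma=(z,U)$ admissible for $Q$,
\[
\EE\Big[\PP\big(z\lrin{U}A'\bigm|\cF_Q\big)^2\Big]\leq C_2\,X^2\,\ell_Q^{4-d}\,w_{Q'}(\sigma)\,.
\]
\end{lemma}

\begin{proof}
Let $\omega,\omega'$ be two configurations that share their outer edges and have independent inner edges.
The pair is described by a product measure, with one coordinate per outer edge and two per inner edge.
The expectation in the statement is the probability that $z\lrin{U}A'$ holds in both $\omega$ and $\omega'$.

On this event, pick self-avoiding paths $\gamma$ and $\gamma'$ from $z$ to $A'$ in $U$, open in $\omega$ and $\omega'$ respectively.
Let $O$ be the set of endpoints of outer edges.
Since $z\in O$, there is a last vertex $v$ of $\gamma'$ that belongs to $\gamma\cap O$.
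After $v$, the path $\gamma'$ uses no outer edge of $\gamma$, because both endpoints of such an edge are in $\gamma\cap O$.
Hence the part of $\gamma$ before $v$, the part of $\gamma$ after $v$ and the part of $\gamma'$ after $v$ use disjoint sets of coordinates.
By the BK inequality, the expectation is at most
\[
\sum_{v\in O}\PP\big(z\lrin{U}v\big)\,\PP(v\lr A')^2\,.
\]
Every $v\in O$ satisfies $\dist(v,Q')\geq\ell_Q-L\geq\ell_Q/2\geq K\ell_{Q'}$.
By \eqref{eq:source} and \eqref{eq:assumeX}, the sum is therefore at most
\[
CX^2\sum_{v\,:\,\dist(v,Q')\geq\ell_Q/2}\langle z-v\rangle^{-\beta}\dist(v,Q')^{4-2d}\,.
\]
Let $D:=\dist(z,Q')\geq\ell_Q$.
For $r\geq\ell_{Q'}$ there are at most $Cr^{d-1}$ points at distance $r$ from $Q'$, so the terms with $|v-z|\geq D/2$ add up to at most $CD^{-\beta}\ell_Q^{4-d}$.
The other terms have $\dist(v,Q')\geq D/2$, and as $\beta<d$ they add up to at most $CD^{d-\beta}D^{4-2d}\leq CD^{-\beta}\ell_Q^{4-d}$.
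None of these constants depends on $M$.
\end{proof}

\section{The percolation recursion on the tree of cubes}
\label{sec:recursion}

From now on, we fix the two parameters of the network by requiring
\begin{equation}
\label{eq:parameters}
\kappa:=\frac1{16C_1}\,,\qquad M\geq2K\,,\qquad C_2M^{4-d}\leq\frac1{8C_1}\,.
\end{equation}
Let $Q_0$ be a cube of level at least one, let $A\subset Q_0$ be non-empty, and let $T$ be the associated tree.
For $Q\in T$ and a source $\sigma=(z,U)$ admissible for $Q$, define
\[
\cA_Q^\sigma:=\big\{z\lrin{U}A\cap Q\big\}\,,\qquad g_Q^\sigma:=\PP\big(\cA_Q^\sigma\bigm|\cF_Q\big)\,.
\]
The quantity that will satisfy the recursion is
\begin{equation}
\label{eq:defX}
X_Q:=\sup_{\sigma\text{ admissible for }Q}\ \frac{\EE\big[\Phi(g_Q^\sigma)\big]}{w_Q(\sigma)}\,,\qquad\text{where }\ \Phi(t):=t+\tfrac12t^2\,.
\end{equation}
Since $\Phi(t)\geq t$, every admissible source satisfies
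\begin{equation}
\label{eq:Xcontrols}
\PP(\cA_Q^\sigma)\leq X_Q\,w_Q(\sigma)\,.
\end{equation}
Moreover, $g_Q^\sigma$ takes values in $[0,1]$ and vanishes outside the $\cF_Q$-measurable event $\{z\lrin{U}Q^*\}$. Lemma~\ref{lem:cube} thus gives
\begin{equation}
\label{eq:apriori}
X_Q\leq\tfrac32C_1\ell_Q^{d-4}\leq1/R_Q\,.
\end{equation}

\begin{proposition}
\label{prop:recursion}
The family $(X_Q)_{Q\in T}$ satisfies \eqref{eq:recursion}. Consequently, $X_Q\leq\cC_Q$ for all $Q\in T$, and $X_{Q_0}\leq\cC_{Q_0}\leq C\capa(A)$.
\end{proposition}

\begin{proof}
Fix a cube $Q\in T$ which is not a leaf and a source $\sigma$ admissible for $Q$, and drop $\sigma$ from the notation.
For $Q'\leftarrow Q$, let $\bar g_{Q'}:=\PP(\cA_{Q'}\mid\cF_Q)$.

\smallskip\noindent
{\it Step 1. The parallel law.}
Given $\cF_Q$, the inner edges are independent, and the events $\cA_{Q'}$ are increasing with union $\cA_Q$.
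Harris' inequality gives
\[
g_Q\leq1-\prod_{Q'\leftarrow Q}(1-\bar g_{Q'})\,.
\]
For $a,b\in[0,1]$ we have $\Phi(a+b-ab)\leq a+b-ab+\frac12(a+b)^2=\Phi(a)+\Phi(b)$.
As $\Phi$ is increasing, induction on the number of children yields
\begin{equation}
\label{eq:parallel}
\Phi(g_Q)\leq\sum_{Q'\leftarrow Q}\Phi(\bar g_{Q'})\,.
\end{equation}

\smallskip\noindent
{\it Step 2. The series law.}
Fix $Q'\leftarrow Q$ and write
\[
\ell:=\ell_{Q'}\,,\qquad X:=X_{Q'}\,,\qquad y:=\frac{\PP(\cA_{Q'})}{w_{Q'}}\,,\qquad\rho:=\frac{\ell^{4-d}}{2C_1}=8R_{Q'}\,.
\]
The variable $g_{Q'}$ vanishes outside $\{z\lrin{U}Q'^{*}\}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:cube},
\[
\PP(\cA_{Q'})^2=\EE[g_{Q'}]^2\leq C_1\ell^{d-4}w_{Q'}\,\EE[g_{Q'}^2]\,.
\]
Since $\sigma$ is admissible for $Q'$, the definition \eqref{eq:defX} then shows that $y+\rho y^2\leq X$.
We deduce that
\begin{equation}
\label{eq:gain}
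y\leq X-\tfrac14\rho X^2\,.
\end{equation}
Indeed, this is immediate if $y\geq X/2$. If $y<X/2$, it follows from $\rho X\leq1$, which holds by \eqref{eq:apriori}.

On the other hand, \eqref{eq:Xcontrols} applied to $Q'$ and to the sources $(v,\ZZ^d)$ is exactly the assumption \eqref{eq:assumeX} for $A'=A\cap Q'$.
Lemma~\ref{lem:twocopies} and \eqref{eq:parameters} give
\begin{equation}
\label{eq:loss}
\frac{\EE[\bar g_{Q'}^2]}{2w_{Q'}}\leq\tfrac12C_2M^{4-d}\ell^{4-d}X^2\leq\tfrac18\rho X^2\,.
\end{equation}
We have $\EE[\bar g_{Q'}]=yw_{Q'}$, so adding \eqref{eq:gain} and \eqref{eq:loss} leads to
\begin{equation}
\label{eq:series}
\frac{\EE[\Phi(\bar g_{Q'})]}{w_{Q'}}\leq X(1-R_{Q'}X)\leq\frac{X_{Q'}}{1+R_{Q'}X_{Q'}}\,.
\end{equation}

\smallskip\noindent
{\it Conclusion.}
Take expectations in \eqref{eq:parallel}, and use \eqref{eq:series} together with $w_{Q'}\leq w_Q$.
Dividing by $w_Q$ and taking the supremum over $\sigma$ gives \eqref{eq:recursion}.
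The last assertions follow from Proposition~\ref{prop:compare} and Lemma~\ref{lem:energy}.
\end{proof}

\begin{remark}
Both features of \eqref{eq:defX} matter.
The quadratic term in $\Phi$ is small enough for \eqref{eq:parallel} to hold with constant one, which is necessary because the number of levels is unbounded. It still produces the gain \eqref{eq:gain}.
The supremum replaces a Harnack inequality: we never have to show that $\PP(v\lr A')$ for a nearby point $v$ is controlled by its value at the original source.
\end{remark}

\section{Estimates on $\PP(z\lr A)$}
\label{sec:point}

\subsection{Upper bound on $\PP(z\lr A)$}

Let $K':=6(K+1)$ and $r\geq2K'M$, and choose $n\geq1$ with $2K'M^n\leq r<2K'M^{n+1}$.
The annulus $\{x:r\leq|x-z|\leq16r\}$ meets a bounded number of cubes $Q_0$ of level $n$, and each of them satisfies
\begin{equation}
\label{eq:cover}
\dist(z,Q_0)\geq r/2\geq K'\ell_{Q_0}\,.
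\end{equation}

\begin{proposition}
\label{prop:annulus}
For every source $(z,U)$, every $r\geq1$ and every $A\subset\{x:r\leq|x-z|\leq16r\}$,
\[
\PP\big(z\lrin{U}A\big)\leq Cr^{-\beta}\capa(A)\,.
\]
\end{proposition}

\begin{proof}
For $r<2K'M$ this is trivial, since a non-empty set has capacity at least one.
Otherwise, the source is admissible for each cube $Q_0$ in \eqref{eq:cover}.
By \eqref{eq:Xcontrols} and Proposition~\ref{prop:recursion}, applied to $A\cap Q_0$, we have $\PP(z\lrin{U}A\cap Q_0)\leq Cr^{-\beta}\capa(A\cap Q_0)$.
We sum over these cubes and use the monotonicity of the capacity.
\end{proof}

The upper bound in Theorem~\ref{thm:general} follows by a union bound over the sets $A_j(z)$.
The term $j=0$ is again handled by $\capa(A_0(z))\geq1$ when $A_0(z)\neq\emptyset$.

\subsection{Lower bound on $\PP(z\lr A)$}
\label{sec:lower}

This is the usual second moment method.
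Write $A_j=A_j(z)$ and $c_j:=\capa(A_j)$, so that $c_j\leq C2^{j(d-4)}$ by Remark~\ref{rem:cap}.
Let $\nu_j$ be $c_j$ times a probability measure of minimal energy on $A_j$, with $\nu_j=0$ if $A_j$ is empty.
Its mass and its energy are both equal to $c_j$.
For a finite set $J$ of indices of the same parity, define
\begin{equation}
\label{eq:Z}
Z_J:=\sum_{j\in J}\sum_{a\in A_j}\nu_j(a)\,\ind_{\{z\lr a\}}\,,\qquad W_J:=\sum_{j\in J}2^{j(2-d)}c_j\,.
\end{equation}
By \eqref{eq:twopoint}, $\EE[Z_J]\geq cW_J$.
For $a\in A_i$ and $b\in A_j$ with $i\leq j$, the bounds \eqref{eq:tree3} and \eqref{eq:star} give
\[
\PP(z\lr a,\ z\lr b)\leq C2^{j(2-d)}\big(2^{i(4-d)}+G_4(a-b)\big)\,.
\]
If $i<j$ are in $J$, then $j\geq i+2$ and $|a-b|\geq2^i$, so the term $G_4(a-b)$ can be dropped. Therefore
\[
\EE[Z_J^2]\leq CW_J+C\sum_{i\in J}2^{i(4-d)}c_i\sum_{j\geq i}2^{j(2-d)}c_j\leq CW_J+C\sum_{i\in J}2^{i(4-d)}c_i\,2^{-2i}\leq CW_J\,.
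\]
Hence $\PP(z\lr A)\geq\EE[Z_J]^2/\EE[Z_J^2]\geq cW_J$ whenever $W_J>0$.
Since $\sup_JW_J\geq\frac12W(z,A)$, Theorem~\ref{thm:general} is proved.

In the setting of Theorem~\ref{thm:main}, at most two of the sets $A_j$ are non-empty, and they have $2^j\asymp\dist(z,A)$.
By Remark~\ref{rem:cap}, $W(z,A)\asymp\dist(z,A)^{2-d}\capa(A)$.
This proves Theorem~\ref{thm:main}, whose last assertion follows from \eqref{eq:twopoint} by letting $|z|\to\infty$.\qed

\section{Estimates on $\PP(A\lr B)$}
\label{sec:twosets}

We prove Theorem~\ref{thm:twosets}. Note that $D\leq|a-b|\leq3D$ for all $a\in A$ and $b\in B$.

\subsection{Upper bound on $\PP(A\lr B)$}

We may assume that $D\geq8L$, since otherwise the right-hand side in the theorem is bounded below.
Split $A$ into a bounded number of pieces of diameter at most $D/8$.
Let $A'$ be one of them, pick $a\in A'$ and set $S:=\Lambda(a,D/2)$.
Cutting an open self-avoiding path from $A'$ to $B$ just before its first exit from $S$, we get from the BK inequality
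\[
\PP(A'\lr B)\leq\sum_{x\in\partial S}\PP\big(x\lrin{\HH_x}A'\big)\,\PP(x\lr B)\,.
\]
For $x\in\partial S$, all points of $A'\cup B$ are at distance between $D/4$ and $4D$ from $x$.
We apply Proposition~\ref{prop:annulus} to the sources $(x,\HH_x)$ and $(x,\ZZ^d)$, and obtain
\[
\PP(A'\lr B)\leq CD^{d-1}\cdot D^{1-d}\capa(A)\cdot D^{2-d}\capa(B)\,.
\]
Summing over the pieces gives the upper bound.

\subsection{Lower bound on $\PP(A\lr B)$}

Let $\mu$ and $\nu$ be probability measures of minimal energy on $A$ and $B$, and let
$Z:=\sum_{a,b}\mu(a)\nu(b)\ind_{\{a\lr b\}}$. Then $\EE[Z]\geq cD^{2-d}$.
Let $a,a'\in A$ and $b,b'\in B$.
By the BK inequality, the connections $a\lr b$ and $a'\lr b'$ occur in distinct clusters with probability at most $CD^{4-2d}$.
Otherwise the four points are connected, and we use \eqref{eq:tree4}.

Applying \eqref{eq:split} twice and using $G_2*G_2*G_2\leq C$, we see that $\cD(a,b;a',b')$ and $\cD(a',b;a,b')$ are at most $CD^{4-2d}$.
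In $\cD(a,a';b,b')$, one of $|a-v|$, $|v-v'|$, $|v'-b|$ is at least $D/3$, and we bound the corresponding factor by $CD^{2-d}$. With \eqref{eq:sigma}, this gives
\[
\cD(a,a';b,b')\leq CD^{2-d}\big(\Sigma(b,b',a')+G_4(a-a')G_4(b-b')+\Sigma(a,a',b')\big)\,.
\]
Both $G_4(a-a')$ and $G_4(b-b')$ are at least $D^{4-d}$, whereas $G_4\leq D^{4-d}$ between a point of $A$ and a point of $B$.
So each $\Sigma$ above is at most $3G_4(a-a')G_4(b-b')$. Altogether,
\[
\EE[Z^2]\leq CD^{4-2d}+\frac{CD^{2-d}}{\capa(A)\capa(B)}\,,
\]
and the lower bound follows from $\PP(A\lr B)\geq\EE[Z]^2/\EE[Z^2]$.\qed

\section{Estimates on the incipient infinite cluster}
\label{sec:iic}

We prove Theorem~\ref{thm:iic}.
The events $\{0\lr A\}$ and $\{0\lr a,\ 0\lr b\}$ are open in the product topology.
Their $\PP_\infty$-probability is thus at most the limit superior of their probability given $0\lr w$.
To take this limit, note that if $h\geq0$ satisfies $\sup_v\langle v\rangle^{2d-4}h(v)<\infty$, then
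\begin{equation}
\label{eq:limit}
\limsup_{|w|\to\infty}\frac1{\tau(0,w)}\sum_vh(v)G_2(v-w)\leq C\sum_vh(v)\,,
\end{equation}
with $C$ independent of $h$.
Indeed, $G_2(v-w)\leq C\tau(0,w)$ when $|v-w|\geq|w|/2$, and the other terms contribute $O(|w|^{4-d})$ to the ratio.

We also need the following estimate, proved in Appendix~\ref{app:path}.

\begin{lemma}
\label{lem:path}
Let $r\geq L$ be an integer and let $|z-x|\geq6r$ and $|w-x|\geq6r$.
The probability that some open self-avoiding path from $z$ to $w$ visits $\Lambda(x,r)$ is at most $Cr^{d-2}G_2(z-x)G_2(w-x)$.
\end{lemma}

\subsection{Upper bound on $\PP_\infty(0\lr A)$}

Let $Q_0$ be a cube of level at least one with $D:=\dist(0,Q_0)\geq K'\ell_{Q_0}$, and let $A\subset Q_0$ be non-empty. We show that
\begin{equation}
\label{eq:iicgoal}
\PP_\infty(0\lr A)\leq CD^{4-d}\,\cC_{Q_0}\,.
\end{equation}
The idea is to sum the hitting probability of $A$ along a path from $0$ to $w$, after removing the regions where this sum overcounts.

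\smallskip\noindent
{\it Step 1. Heavy cubes.}
Call a cube $Q\in T\setminus\{Q_0\}$ \emph{heavy} if $R_Q\cC_Q>1$. In particular, all leaves are heavy.
Let $T'$ be the set of cubes of $T\setminus\{Q_0\}$ with no heavy strict ancestor, and let $\cH$ be the set of heavy cubes in $T'$.
Put $a_Q:=\cC_Q/(1+R_Q\cC_Q)$, and note that $a_Q\geq\frac12\min(\cC_Q,1/R_Q)$.
In view of \eqref{eq:apriori} and Proposition~\ref{prop:recursion},
\begin{equation}
\label{eq:aQ}
X_Q\leq2a_Q\quad\text{for }Q\in T'\,,\qquad\ell_Q^{d-4}\leq Ca_Q\quad\text{for }Q\in\cH\,.
\end{equation}
If $Q\neq Q_0$ is not heavy, \eqref{eq:conductance} gives $\sum_{Q'\leftarrow Q}a_{Q'}=\cC_Q\leq2a_Q$.
The sum of $a_Q$ over the $k$-th generation of $T'$ is therefore at most $2^{k-1}\cC_{Q_0}$, and
\begin{equation}
\label{eq:packing}
\sum_{Q\in T'}\ell_Q^2\,a_Q\leq\ell_{Q_0}^2\,\cC_{Q_0}\sum_{k\geq1}2^{k-1}M^{-2k}\leq D^2\,\cC_{Q_0}\,.
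\end{equation}

\smallskip\noindent
{\it Step 2. Decomposition of the event.}
Let $\hat Q:=\{v:\dist(v,Q)<K\ell_Q\}$ and $\cB:=\bigcup_{Q\in\cH}\hat Q$.
Suppose that $0\lr w$ and $0\lr A$, and pick an open self-avoiding path $\gamma$ from $0$ to $w$.
Follow an open path from $A$ to $0$ until it first meets $\gamma$, at a vertex $v$.
Either $\gamma$ visits $\hat Q$ for some $Q\in\cH$, or $v\notin\cB$.
In the first case we use Lemma~\ref{lem:path}, with $x\in Q$ and $r=(K+1)\ell_Q$.
In the second case, $v$ is joined to $0$, $w$ and $A$ by edge-disjoint open paths, and we use the BK inequality and \eqref{eq:limit}. We get
\begin{equation}
\label{eq:iicsplit}
\PP_\infty(0\lr A)\leq CD^{2-d}\sum_{Q\in\cH}\ell_Q^{d-2}+C\sum_{v\notin\cB}G_2(v)\,\PP(v\lr A)\,.
\end{equation}
By \eqref{eq:aQ} and \eqref{eq:packing}, the first term is at most $CD^{4-d}\cC_{Q_0}$.

\smallskip\noindent
{\it Step 3. The sum over $v\notin\cB$.}
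Fix $x_0\in Q_0$.
For $v\notin\hat Q_0$, \eqref{eq:Xcontrols} gives $\PP(v\lr A)\leq C\cC_{Q_0}G_2(v-x_0)$.
These points contribute at most $C\cC_{Q_0}G_4(x_0)\leq CD^{4-d}\cC_{Q_0}$.

Now let $v\in\hat Q_0\setminus\cB$, and write $Q^-$ for the parent of $Q$.
Each point of $A$ lies in a cube $Q\in\cH$, for which $v\notin\hat Q$.
Along the chain of cubes leading to it from $Q_0$, we therefore find some $Q\in T'$ with $v\in\widehat{Q^-}\setminus\hat Q$.
A union bound and \eqref{eq:Xcontrols} give
\[
\PP(v\lr A)\leq\sum_{Q\in T'}\ind_{\{v\in\widehat{Q^-}\}}\,X_Q\,\ell_Q^{2-d}\,.
\]
The set $\widehat{Q^-}$ has at most $C\ell_Q^d$ points, and $G_2\leq CD^{2-d}$ on $\hat Q_0$.
By \eqref{eq:aQ} and \eqref{eq:packing}, the points of $\hat Q_0\setminus\cB$ also contribute at most $CD^{4-d}\cC_{Q_0}$ to \eqref{eq:iicsplit}.
This proves \eqref{eq:iicgoal}.

\smallskip\noindent
{\it Conclusion.}
Let $A\subset\ZZ^d$ be arbitrary. Combining \eqref{eq:cover}, \eqref{eq:iicgoal} and Lemma~\ref{lem:energy}, we obtain
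\[
\PP_\infty\big(0\lr A_j(0)\big)\leq C2^{j(4-d)}\capa\big(A_j(0)\big)\,,
\]
this bound being trivial when $2^j<2K'M$.
A union bound and the Borel--Cantelli lemma give the first part of Theorem~\ref{thm:iic}.

\subsection{Lower bound on $\PP_\infty(0\lr A)$}

We apply \eqref{eq:tree4} to the points $0,a,b,w$.
Each of the three diagrams has the form $\sum_{v'}h(v')G_2(v'-w)$, with
\[
h(v')=G_2(v'-x_3)\sum_vG_2(x_1-v)G_2(x_2-v)G_2(v-v')
\]
and $(x_1,x_2,x_3)$ a permutation of $(0,a,b)$.
By \eqref{eq:star}, $h$ satisfies the assumption of \eqref{eq:limit}.
By \eqref{eq:sigma}, $\sum_{v'}h(v')\leq C\Sigma(0,a,b)$. Hence, for $a\in A_i(0)$ and $b\in A_j(0)$,
\[
\PP_\infty(0\lr a,\ 0\lr b)\leq C\,\Sigma(0,a,b)\leq
\begin{cases}
C2^{j(4-d)}G_4(a-b)&\text{if }i=j\,,\\
C2^{i(4-d)}2^{j(4-d)}&\text{if }|i-j|\geq2\,.
\end{cases}
\]
Let $Z_J$ be as in \eqref{eq:Z} with $z=0$, and let $\Gamma_J:=\sum_{j\in J}2^{j(4-d)}c_j$.
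The last display gives $\EE_\infty[Z_J^2]\leq C(\Gamma_J+\Gamma_J^2)$, while \eqref{eq:iiclower} gives $\EE_\infty[Z_J]\geq c\Gamma_J$.
The second moment method yields $\PP_\infty(0\lr A)\geq c\min\{1,\Gamma_J\}$, and $\sup_J\Gamma_J\geq\frac12\Gamma(A)$.

Finally, if $\Gamma(A)=\infty$, then $\Gamma(A\setminus\Lambda(0,n))=\infty$ for every $n$.
The decreasing events $\{0\lr A\setminus\Lambda(0,n)\}$ all have probability at least $c$, and so does their intersection.\qed

\appendix

\section{About open paths that visit a box}
\label{app:path}

We prove Lemma~\ref{lem:path}.
A path that crosses an annulus of width $r$ either spends at least $r^2$ steps in it, or moves unusually fast at some scale.
We detect the second case by a chaining argument in the manner of Garsia, Rodemich and Rumsey.

Let $S:=\Lambda(x,3r)$ and $\Theta:=G_2(z-x)G_2(w-x)$.
Let $Y_0$ be the number of $v\in S$ such that $z\lr v$ and $v\lr w$ occur disjointly.
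The BK inequality gives $\EE[Y_0]\leq Cr^d\Theta$.

For $n\geq1$, let $E_n(v,v')$ be the event that $v$ and $v'$ are joined by an open path with at most $n$ edges.
If each open edge is closed independently with probability $1/(2n)$, a given such path stays open with probability at least $1/2$.
So \eqref{eq:nearcritical} gives
\[
\PP\big(E_n(v,v')\big)\leq2\,\tau_{p_c(1-1/(2n))}(v,v')\leq C\,G_2(v-v')\,e^{-c|v-v'|/\sqrt n}\,.
\]
Let $Y_n$ be the sum of $|v-v'|^4$ over the pairs $(v,v')\in S^2$ for which $z\lr v$, $E_n(v,v')$ and $v'\lr w$ occur disjointly.
The BK inequality gives $\EE[Y_n]\leq Cr^dn^3\Theta$.

On the event of the lemma, the path has a portion $\gamma_0,\dots,\gamma_N$ that goes from $\Lambda(x,r)$ to the first subsequent vertex outside $\Lambda(x,2r)$.
This portion stays in $S$, and $|\gamma_N-\gamma_0|\geq r$.
If $N\geq r^2$, then $Y_0\geq r^2$.

Suppose that $N<r^2$, and let $m:=\lceil\log_2(N+1)\rceil$, so that $2^m\leq2r^2$.
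For $0\leq k\leq m$, let $I_k$ consist of the first $\min(2^k,N+1)$ indices, and let $\bar\gamma_k$ be the average of $\gamma_i$ over $i\in I_k$.
By Jensen's inequality, for $1\leq k\leq m$,
\[
|\bar\gamma_k-\bar\gamma_{k-1}|^4\leq\frac1{|I_{k-1}||I_k|}\sum_{i\in I_{k-1},\,i'\in I_k}|\gamma_i-\gamma_{i'}|^4\leq8\cdot4^{-k}\,Y_{2^k}\,.
\]
The same bound holds starting from the other end of the portion, and both chains end at the average of the whole portion.
Therefore
\[
r\leq2\sum_{k=1}^m\big(8\cdot4^{-k}Y_{2^k}\big)^{1/4}\,.
\]
Since $\sum_{k\leq m}(2^k/r^2)^{1/8}\leq C$, some power of two $n\leq2r^2$ satisfies $(n^{-2}Y_n)^{1/4}\geq cr(n/r^2)^{1/8}$, that is, $Y_n\geq c\,n^{5/2}r^3$.
By Markov's inequality, the probability in the lemma is at most
\[
Cr^{d-2}\Theta+C\sum_{k\,:\,2^k\leq2r^2}r^{d-3}\,2^{k/2}\,\Theta\leq Cr^{d-2}\Theta\,.\qed
\]

\section{Capacity of flat cubes}
\label{app:flat}

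We prove Corollary~\ref{cor:subspace}.
For $n\geq2$, let $F_n:=\{0,\dots,n-1\}^k\times\{0\}^{d-k}$ and $s_n:=\sum_{j\geq0:\,2^j\leq n}2^{j(k+4-d)}$.
The uniform measure on $F_n$ has energy at most $Cn^{-k}s_n$.

Conversely, the sum of $2^{j(4-d)}$ over those $j\geq0$ for which $x$ and $y$ lie in the same dyadic cube of side $2^j$ is at most $CG_4(x-y)$.
When $2^j\leq n$, the set $F_n$ meets at most $(2n/2^j)^k$ such cubes.
By the Cauchy--Schwarz inequality, every probability measure on $F_n$ has energy at least $cn^{-k}s_n$. Hence
\[
\capa(F_n)\asymp\frac{n^k}{s_n}\asymp
\begin{cases}
n^k&\text{if }k<d-4\,,\\
n^{d-4}/\log n&\text{if }k=d-4\,,\\
n^{d-4}&\text{if }k>d-4\,.
\end{cases}
\]
Take $A=V_k$ and $r=\dist(z,V_k)$.
The set $A_j(z)$ is empty if $2^{j+1}\leq r$, is always contained in a translate of $F_{2^{j+2}}$, and contains a translate of $F_{2^j}$ if $2^j\geq r$.
For $r\geq2$, it follows that $W(z,V_k)\asymp r^{2-d}\capa(F_r)$, and Theorem~\ref{thm:general} gives the three estimates.
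For $z=0$, the $j$-th term of $\Gamma(V_k)$ is of order $2^{j(k+4-d)}$, $1/j$ or $1$ in the three cases, which gives the last assertion.\qed

\end{document}
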